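# Entrywise recovery in smooth latent variable models: the minimax rate and the polynomial-time rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe a noisy version of the $n\times n$ matrix $M_{ij}=f(u_i,u_j)$, where $f$ is an unknown $\alpha$-Hölder function and the positions $u_i\in[0,1]^d$ are unobserved. We prove that the minimax rate for estimating all entries uniformly is $(\log n/n)^{\alpha/(2\alpha+d)}$ for every $\alpha>0$. No rank, eigengap or identifiability assumption is made. A semidefinite program attains $n^{-\alpha/(2\alpha+2d)}$, and under the partite planted clique conjecture no polynomial-time estimator has a better exponent. We also find the minimax rate for sparse graphs and rectangular panels, and the exact sparsity threshold for uniform consistency.

## 1. The problem and the results

### 1.1 Models

Fix $\Lambda>0$. For $\alpha>0$ put $s=\lceil\alpha\rceil-1$. Let $\mathcal H(\alpha,d)$ consist of the functions in $C^s([0,1]^d)$ whose partial derivatives of order $s$ are $(\alpha-s)$-Hölder with constant $\Lambda$. The sparsity parameter $\rho=\rho_n\in[1/n,1]$ is known.

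**Graph model.** The positions $u_1,\dots,u_n$ are i.i.d. uniform on $[0,1]^d$. The graphon $f$ lies in the class $\mathcal F$ of symmetric $[0,1]$-valued functions with $f(\cdot,v)\in\mathcal H(\alpha,d)$ for all $v$. Put $M_{ij}=f(u_i,u_j)$. Given the positions, edges appear independently with probabilities $\rho M_{ij}$. Let $Y$ be the adjacency matrix divided by $\rho$, and let $E=Y-M$.

**Panel model.** The positions $u_1,\dots,u_n\in[0,1]^{d_1}$ and $v_1,\dots,v_m\in[0,1]^{d_2}$ are independent and uniform, and $\log m\asymp\log n$. The function $f$ is $[0,1]$-valued, with $f(\cdot,v)\in\mathcal H(\alpha_1,d_1)$ and $f(u,\cdot)\in\mathcal H(\alpha_2,d_2)$. We observe $Y=M+E$, where $M_{ij}=f(u_i,v_j)$. Given the positions, the $E_{ij}$ are independent and centred. For a constant $\sigma$, one of the following holds:

- **(B)** $|E_{ij}|\le\sigma/\rho$ and $\operatorname{Var}E_{ij}\le\sigma^2/\rho$.
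- **(G)** $\rho=1$ and the $E_{ij}$ are $\sigma$-sub-Gaussian.

Case (B) includes matrix completion, in which bounded entries are seen with probability $\rho$, divided by $\rho$, and otherwise set to zero.

The loss is $\|\hat M-M\|_{\max}=\max_{i,j}|\hat M_{ij}-M_{ij}|$, with $i\ne j$ in the graph model. Constants $c,C$ depend only on the fixed parameters, and $n$ is sufficiently large.

### 1.2 Previous results

For **mean squared error**, minimax rates are due to Gao, Lu and Zhou [12] and Klopp, Tsybakov and Verzelen [15]. Xu [22] bounded the error of spectral thresholding, and Luo and Gao [18] proved low-degree computational lower bounds. For dense piecewise Lipschitz graphons with $d=1$, Zhang, Levina and Zhu [24] bounded the root mean squared error of the worst row by $C(\log n/n)^{1/4}$.

For **entrywise error**, the results I know fall into three groups.

1. *Smoothness alone.* Nearest-neighbour methods give uniform consistency or entrywise bounds for Lipschitz $f$ and sufficiently dense data [10, 17, 23]. Comparing rows directly requires $\rho\gg n^{-1/2}$; see [4]. These results have no matching lower bounds.
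2. *Spectral assumptions.* Borgs, Chayes, Shah and Yu [4] prove uniform consistency for $n\rho\ge(\log n)^{1+c}$ when $f$ has finite rank and known spectrum. For approximately low-rank $f$, their bound contains an approximation error. Tang and Cape [21] allow infinite rank under eigengap conditions.
3. *Identifiability assumptions.* Feng [11] and Deaner, Hsiang and Zeleneev [8] obtain nonparametric regression rates. They need smoothness in only one argument, but assume that similar rows have close latent positions. Aalipur and Kilby [1] make a similar assumption.

To my knowledge, neither the entrywise minimax rate over the Hölder class nor the best polynomial-time rate was known, even for $\alpha=d=\rho=1$.

### 1.3 New results

**Theorem 1 (graphs).** Put
$$
\varepsilon_{\rm stat}=\min\Big\{1,\Big(\frac{\log n}{n\rho}\Big)^{\frac{\alpha}{2\alpha+d}}\Big\},\qquad
\varepsilon_{\rm poly}=\max\Big\{\varepsilon_{\rm stat},\,(n\rho)^{-\frac{\alpha}{2\alpha+2d}}\Big\}.
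$$

**(a)** Some estimator has loss at most $C\varepsilon_{\rm stat}$ with probability at least $1-n^{-2}$, for every $f\in\mathcal F$.

**(b)** For some $f=f_n\in\mathcal F$, every estimator has loss at least $c\,\varepsilon_{\rm stat}$ with probability at least $3/4$, even if it knows $f$.

**(c)** A polynomial-time estimator has loss at most $C\varepsilon_{\rm poly}$ with probability at least $1-n^{-2}$, for every $f\in\mathcal F$.

**(d)** Let $\rho=1$ and $\beta>\alpha/(2\alpha+2d)$. Assume the partite planted clique conjecture, stated in Section 6. Then no randomized polynomial-time estimator has loss at most $n^{-\beta}$ with probability at least $2/3$ for all $f\in\mathcal F$ and all large $n$.

For dense Lipschitz graphons with $d=1$, the two rates are $(\log n/n)^{1/3}$ and $n^{-1/4}$. On this class, our polynomial-time bound for the worst *entry* is smaller than the bound of [24] for the worst *row*.

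**Theorem 2 (panels).** Put $\gamma_1=d_1/\alpha_1$, $\gamma_2=d_2/\alpha_2$, and
$$
e_1=\Big(\frac{\log n}{n\rho}\Big)^{\frac1{2+\gamma_1}},\quad
e_2=\Big(\frac{\log n}{m\rho}\Big)^{\frac1{2+\gamma_2}},\quad
e_3=\big(\rho\min\{n,m\}\big)^{-\frac1{2+\gamma_1+\gamma_2}}.
$$
In the panel model, (a) and (c) hold with
$$\varepsilon_{\rm stat}=\min\{1,\max(e_1,e_2)\},\qquad \varepsilon_{\rm poly}=\max\{\varepsilon_{\rm stat},e_3\}.$$
Statement (b) holds for standard Gaussian noise with $\rho=1$, and for $\mathrm{Bernoulli}(M_{ij})$ entries seen with probability $\rho$.

**Theorem 3 (consistency threshold).** In the graph model, allow any fixed latent distribution on a compact metric space and any fixed continuous graphon. If $n\rho/\log n\to\infty$, a single polynomial-time estimator has loss tending to zero in probability in all these models. Otherwise, there is a fixed $C^\infty$ graphon on $[0,1]^2$ for which no estimator has loss tending to zero in probability.

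Only Theorem 1(d) is conditional. For sparse graphs, Proposition 8 gives unconditional low-degree evidence for the same barrier. I do not claim that $\varepsilon_{\rm poly}$ is optimal for unbalanced panels. The estimators in Theorems 1 and 2 use the smoothness and dimension parameters.

### 1.4 The idea

Hörmann and Jammoul [13] treat noisy samples of curves as a factor model with a growing number $R$ of factors. They recover all values uniformly by principal components. Their estimate can be written as $PY$, where $P$ minimizes $\|(\mathrm{Id}-P)Y\|_{\rm op}$ over orthogonal projections of rank $R$. The smoother is learned from the whole sample and never uses the sampling positions. This is what our problem needs, since its positions are hidden.

A projection can have large absolute row sums, so it can magnify a uniformly small approximation error. Our smoother is also learned from the data, but under a different constraint. We learn a matrix with bounded absolute row sums and entries of size $O(1/k)$. Its trace is $O(n/k)$, which plays the role of $R$.

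Fitting a filter under a constraint satisfied by an oracle filter also goes back to Juditsky and Nemirovski [14]. Our last two steps resemble synthetic control [2].

## 2. The estimator

We treat both models together. In the graph model, set $m=n$, $\alpha_1=\alpha_2=\alpha$ and $d_1=d_2=d$.

For a finite set $I$ and an integer $1\le k\le|I|$, define
$$
W(I,k)=\{w\in\mathbb R^I:\ \|w\|_1\le1,\ \|w\|_\infty\le1/k\}.
$$
Its elements satisfy $\|w\|_2^2\le1/k$. Its extreme points have exactly $k$ nonzero coordinates, each equal to $\pm1/k$.

Fix integers $k_1,k_2$ and a constant $K\ge1$. For $X\in\mathbb R^{I\times J}$, define the norms
$$
\|X\|_\square=\max_{a\in W(I,k_1),\,b\in W(J,k_2)}a^\top Xb,\qquad
\|X\|_\diamond=\min_{X=X'+X''}\Big(\|X'\|_{\max}+\frac{\|X''\|_{\rm op}}{\sqrt{k_1k_2}}\Big).
$$
The $\ell_1$ and $\ell_2$ bounds on $a$ and $b$ give
$$
\|X\|_\square\le\|X\|_\diamond\le\|X\|_{\max}. \tag{1}
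$$
Let $\star$ be $\square$ for the minimax estimator and $\diamond$ for the polynomial-time estimator.

Split the row and column indices into five groups by their residues modulo 5. For a target entry $(i,j)$, choose three distinct residues different from those of $i$ and $j$. Let $I$ be the rows with the first residue. Let $J$ and $L$ be the columns with the second and third.

**Step 1.** Among $I\times I$ matrices $S$ whose rows all lie in $K\,W(I,k_1)$, let $\hat S$ minimize
$$\|(\mathrm{Id}-S)Y_{IJ}\|_\star .$$

**Step 2.** Among $b\in K\,W(L,k_2)$, let $\hat b$ minimize
$$\|\hat S(Y_{Ij}-Y_{IL}b)\|_\infty .$$

**Step 3.** Output $\hat M_{ij}=Y_{iL}\hat b$.

It suffices to minimize to additive accuracy $1/(nm)$, by a rule that uses only the data in the objective. For $\star=\diamond$, Step 1 is a semidefinite program whose variables can be restricted to an explicit bounded set. Step 2 is a linear program. This version therefore runs in polynomial time.

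## 3. A deterministic bound

Call a set $I$ of rows **$(K,k,\delta)$-reproducing** if, for every row $r$ of $M$, there is $a_r\in K\,W(I,k)$ such that
$$
|M_{rl}-a_r^\top M_{Il}|\le\delta\quad\text{for every column }l .
$$
Define reproducing sets of columns by transposition. This is the only property of $M$ that we use.

**Proposition 4.** Let $\delta\ge1/(nm)$. Suppose that $I$ is $(K,k_1,\delta)$-reproducing and that $J$ and $L$ are $(K,k_2,\delta)$-reproducing. Let $S^\circ$ have rows $a_r^\top$, $r\in I$, and put
$$
\eta=\max\big\{\|E_{IJ}\|_\star,\ \|S^\circ E_{IJ}\|_{\max},\ \|\hat SE_{I,L\cup\{j\}}\|_{\max},\ |E_{iL}\hat b|\big\}.
$$
Then $|\hat M_{ij}-M_{ij}|\le19K^4(\delta+\eta)$.

*Proof.* Write $t=\delta+\eta$.

*(i) The smoother fits the training signal.* The matrix $S^\circ$ is feasible in Step 1, and
$$(\mathrm{Id}-S^\circ)Y_{IJ}=(\mathrm{Id}-S^\circ)M_{IJ}+E_{IJ}-S^\circ E_{IJ}.$$
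By (1), its objective value is at most $\delta+2\eta$. Allowing for the optimization error and using (1) again, we get $\|(\mathrm{Id}-\hat S)Y_{IJ}\|_\square\le2t$.

Let $a\in W(I,k_1)$. The vector $\hat S^\top a$ is a combination of the rows of $\hat S$ with coefficients of $\ell_1$ norm at most one. So it lies in $K\,W(I,k_1)$, and
$$
(\mathrm{Id}-\hat S)^\top a\in2K\,W(I,k_1). \tag{2}
$$
Hence $\|(\mathrm{Id}-\hat S)E_{IJ}\|_\square\le2K\eta$, which gives
$$
\|(\mathrm{Id}-\hat S)M_{IJ}\|_\square\le4Kt. \tag{3}
$$

*(ii) The fit extends to every column.* Since $J$ is reproducing, any column $l$ satisfies $M_{Il}=M_{IJ}b_l+e$ with $b_l\in K\,W(J,k_2)$ and $\|e\|_\infty\le\delta$. By (2) and (3),
$$
|a^\top(\mathrm{Id}-\hat S)M_{Il}|\le4K^2t+2K\delta\le6K^2t
\quad\text{for all }a\in W(I,k_1). \tag{4}
$$

*(iii) The smoothed residual is small.* For $b\in K\,W(L,k_2)$, put $D(b)=M_{\cdot j}-M_{\cdot L}b$, a vector indexed by all rows. The objective of Step 2 differs from $\|\hat SD(b)_I\|_\infty$ by at most $2K\eta$, uniformly in $b$.

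Since $L$ is reproducing, some feasible $b^\circ$ has $\|D(b^\circ)\|_\infty\le\delta$. It follows that $\|\hat SD(b^\circ)_I\|_\infty\le K\delta$. Thus $D=D(\hat b)$ satisfies
$$
\|\hat SD_I\|_\infty\le K\delta+4K\eta+\delta\le4Kt. \tag{5}
$$

*(iv) The residual is small at row $i$.* Write
$$
D_i=(D_i-a_i^\top D_I)+a_i^\top(\mathrm{Id}-\hat S)D_I+a_i^\top\hat SD_I .
$$
The vector $D$ is a combination of columns of $M$ with coefficients of $\ell_1$ norm at most $2K$. So the first term is at most $2K\delta$ in absolute value. By (4) applied to $a_i/K$, the second is at most $12K^4t$. By (5), the third is at most $4K^2t$.

Therefore $|D_i|\le18K^4t$. Finally, $\hat M_{ij}-M_{ij}=-D_i+E_{iL}\hat b$. ∎

## 4. Upper bounds

**Lemma 5 (noise).** Let $k=\min(k_1,k_2)$ and suppose $\rho k\ge\log n$. Condition on positions for which all groups are reproducing, and fix the reproducing weights. With probability at least $1-n^{-3}$, simultaneously for all targets,
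$$
\eta\le C\sqrt{\frac{\log n}{\rho k}}\quad\text{if }\star=\square,\qquad
\eta\le C\sqrt{\frac{\log n}{\rho k}}+C\sqrt{\frac{n+m}{\rho k_1k_2}}\quad\text{if }\star=\diamond .
$$

*Proof.* The entries of $E_{IJ}$, $E_{I,L\cup\{j\}}$ and $E_{iL}$ are jointly independent. In the graph model, they belong to distinct unordered pairs of distinct vertices and satisfy (B).

Let $w$ be fixed weights on independent entries, with $\|w\|_1\le1$ and $\|w\|_\infty\le1/p$. Bernstein's inequality, or the sub-Gaussian tail bound, gives
$$
\Pr\Big(\Big|\sum_e w_eE_e\Big|>C\sqrt{\frac{x}{\rho p}}+C\frac{x}{\rho p}\Big)\le2e^{-x}. \tag{6}
$$

The matrix $S^\circ$ is fixed. The matrix $\hat S$ depends only on $Y_{IJ}$, and $\hat b$ depends only on $Y_{I,J\cup L\cup\{j\}}$. So in each of the last three terms defining $\eta$, the weights are independent of the noise they multiply. Apply (6) with $p=k$ and $x=C\log n$, and take a union bound over entries and targets. These three terms are then at most $C\sqrt{\log n/(\rho k)}$.

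The maximum defining $\|E_{IJ}\|_\square$ is attained at one of at most $(2n)^{k_1}(2m)^{k_2}$ pairs of extreme points. Apply (6) with $p=k_1k_2$ and $x=C(k_1+k_2)\log n$. Since $x/p\le2C\log n/k$, a union bound gives $\|E_{IJ}\|_\square\le C\sqrt{\log n/(\rho k)}$.

For $\diamond$, we use the following bound [3, Corollary 3.12 and Remark 3.13]. Let $X$ be a symmetric $N\times N$ matrix with independent centred entries on and above the diagonal. Suppose its entries are bounded by $B$ and its row sums of variances are at most $V$. Then
$$\Pr(\|X\|_{\rm op}>C\sqrt V+x)\le Ne^{-cx^2/B^2}.$$
Under (B), apply this to the symmetric dilation of $E_{IJ}$. With the required probability,
$$
\|E_{IJ}\|_{\rm op}\le C\sqrt{(n+m)/\rho}+C\sqrt{\log n}/\rho\le C'\sqrt{(n+m)/\rho}.
$$
Under (G), the same conclusion follows from a union bound over $1/4$-nets of the two unit spheres, which have at most $9^{n+m}$ pairs. Finally, $\|E_{IJ}\|_\diamond\le\|E_{IJ}\|_{\rm op}/\sqrt{k_1k_2}$. ∎

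The next lemma is the standard local polynomial construction. Its weights are used only in the analysis.

**Lemma 6 (reproduction).** There are constants $K,C$ with the following property. Suppose $h\le1$, $nh^{d_1}\ge C\log n$ and $k_1=\lceil nh^{d_1}\rceil\le n/6$. With probability at least $1-n^{-3}$, all five row groups are $(K,k_1,Ch^{\alpha_1})$-reproducing. The analogous statement holds for columns.

*Proof.* Write $d=d_1$ and $\alpha=\alpha_1$. Partition $[0,1]^d$ into cubes of side $h'=1/\lceil1/h\rceil\in[h/2,h]$. For a cube $Q$ with lower corner $z$, let $\psi(u)$ be the vector of monomials of degree at most $s$ in $(u-z)/h'$. For a group $I$, put
$$
G=\sum_{r\in I:\,u_r\in Q}\psi(u_r)\psi(u_r)^\top .
$$
The monomials are linearly independent on the unit cube, so $\mathbb EG\succeq c\,nh^d\,\mathrm{Id}$.

Each entry of $G$ is a sum of independent $[0,1]$-valued variables, with total mean at most $nh^d$. By Bernstein's inequality, outside an event of probability $C\exp(-c'nh^d)$, we have $G\succeq(c/2)nh^d\,\mathrm{Id}$ and $Q$ contains at most $2nh^d$ points of $I$. A union bound covers all groups and the at most $2^dn$ cubes.

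For $u\in Q$ and $r\in I$, define
$$
a(u)_r=\psi(u)^\top G^{-1}\psi(u_r)\,\mathbf 1\{u_r\in Q\}.
$$
Then $\|a(u)\|_\infty\le C/(nh^d)$ and $\|a(u)\|_1\le C$. Thus $a(u)\in K\,W(I,k_1)$ for a constant $K$. Also, $\sum_ra(u)_rP(u_r)=P(u)$ for every polynomial $P$ of degree at most $s$.

By Taylor's theorem, every $g\in\mathcal H(\alpha,d)$ is within $Ch^\alpha$ of such a polynomial on $Q$. Hence $|g(u)-\sum_ra(u)_rg(u_r)|\le Ch^\alpha$. Apply this to $g=f(\cdot,v)$ for every $v$. ∎

**Proof of (a) and (c) in Theorems 1 and 2.** Let $\varepsilon=\varepsilon_{\rm stat}$ for $\square$ and $\varepsilon=\varepsilon_{\rm poly}$ for $\diamond$. If $\varepsilon$ exceeds a sufficiently small constant, output $\hat M=0$. Otherwise take
$$
k_1=\lceil n\varepsilon^{\gamma_1}\rceil,\qquad k_2=\lceil m\varepsilon^{\gamma_2}\rceil .
$$
Since $\varepsilon\ge\max(e_1,e_2)$, we have $\rho\min(k_1,k_2)\ge\varepsilon^{-2}\log n$. Lemma 6 applies with bandwidths $\varepsilon^{1/\alpha_1}$ and $\varepsilon^{1/\alpha_2}$, and gives $\delta=C\varepsilon$. For $\diamond$, the inequality $\varepsilon\ge e_3$ also gives
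$$
\frac{n+m}{\rho k_1k_2}\le\frac{2}{\rho\min(n,m)\,\varepsilon^{\gamma_1+\gamma_2}}\le2\varepsilon^2 .
$$
In both cases Lemma 5 gives $\eta\le C\varepsilon$. Proposition 4 finishes the proof. ∎

**Proof of the first half of Theorem 3.** Put $\tau=\log n/(n\rho)\to0$. Use $\star=\diamond$, $K=1$ and $k_1=k_2=k=\lceil n\tau^{1/4}\rceil=o(n)$.

Fix $\delta>0$. By uniform continuity, the latent space has a finite Borel partition such that $\sup_v|f(u,v)-f(u',v)|\le\delta$ whenever $u,u'$ share a cell. Almost surely, cells of measure zero contain no positions. With probability tending to one, every other cell contains at least $k$ positions from each group. Averaging over $k$ of these shows that every group is $(1,k,\delta)$-reproducing.

Lemma 5 gives $\eta\le C(\tau^{3/8}+\tau^{1/4})$. By Proposition 4, the loss is at most $19\delta+o(1)$ with probability tending to one. The estimator does not depend on $\delta$, so it is consistent. ∎

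## 5. Minimax lower bounds

Let $\phi_0:\mathbb R^d\to[0,1]$ be smooth, supported in $(0,1/2)^d$, and equal to one on some cube. Put $\phi(t)=\phi_0(t)-\phi_0(\mathbf 1-t)$. If $t$ is uniform on $[0,1]^d$, then $\phi(t)$ has a symmetric law on $[-1,1]$ with an atom at $1$.

For $h\le1/4$ and $0<\theta\le1$, put $g(u)=\phi(u/h)$ and $\bar g(u)=g(\mathbf 1-u)$. These have disjoint supports. Define
$$
f_1(u,v)=\tfrac12+\tfrac\theta2\,g(u)g(v),\qquad
f_2(u,v)=\tfrac12+\tfrac\theta2\big(g(u)\bar g(v)+\bar g(u)g(v)\big).
$$
The order-$s$ derivatives of $g$ have $(\alpha-s)$-Hölder constant at most $Ch^{-\alpha}$. So there is $c_1\in(0,1/2]$ such that
$$
\theta\le c_1h^\alpha\quad\Longrightarrow\quad f_1,f_2\in\mathcal F. \tag{7}
$$

**Lemma 7.** Suppose $nh^d\to\infty$ and $nh^d\rho\theta^2\le\frac1{10}\log n$. Under $f_1$, every estimator has loss at least $\theta/4$ with probability at least $4/5-o(1)$.

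*Proof.* Put $x_i=g(u_i)$. Both $M$ and the conditional law of the graph depend only on $x$. With probability $1-o(1)$, the vector $x$ has at least two ones and at most $2nh^d\le n/2$ nonzero coordinates. Condition on this permutation-invariant event.

Choose $T$ uniformly among the ones of $x$. Let $x'$ be $x$ with coordinate $T$ set to zero, and reveal $x'$ to the estimator. By exchangeability, given $x'$, the index $T$ is uniform on $Z=\{i:x'_i=0\}$. Moreover $|Z|\ge n/2$.

Fix $j$ with $x'_j=1$. For $i\in Z$ we have $M_{ij}=\frac12+\frac\theta2\mathbf 1\{i=T\}$. If the loss is below $\theta/4$, then $T$ is the unique maximizer of $\hat M_{ij}$ over $i\in Z$.

Let $P_0$ be the law of the graph generated from $x'$. Let $P_i$ be its law when coordinate $i\in Z$ is changed to one. These laws differ on at most $2nh^d$ edges. On each such edge, the Kullback–Leibler divergence is at most the $\chi^2$ divergence, which is at most
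$$
\frac{(\rho\theta/2)^2}{(\rho/2)(1-\rho/2)}\le\rho\theta^2. \tag{8}
$$
Thus $\mathrm{KL}(P_i\|P_0)\le\frac15\log n$. By Fano's inequality, the probability of identifying $T$ is at most
$$\frac{\frac15\log n+\log2}{\log(n/2)}=\tfrac15+o(1).\qquad∎$$

**Proof of Theorem 1(b).** Take $h=\varepsilon_{\rm stat}^{1/\alpha}/4$ and $\theta=ch^\alpha$, with $c$ small. Then $nh^d\to\infty$ and $nh^d\rho\theta^2\le c^2\log n$. Apply (7) and Lemma 7. ∎

**Proof of the second half of Theorem 3.** Suppose $n\rho\le B\log n$ along a subsequence. Apply Lemma 7 along it, with $d=1$, $h=1/4$ and a fixed $\theta\in(0,1]$ satisfying $B\theta^2\le2/5$. ∎

**Proof of (b) in Theorem 2.** Put $\varepsilon=\varepsilon_{\rm stat}$, $h_1=\varepsilon^{1/\alpha_1}/4$, $h_2=\varepsilon^{1/\alpha_2}/4$ and $\theta=c\varepsilon$. Using $\phi$ in the appropriate dimensions, take
$$f(u,v)=\tfrac12+\tfrac\theta2\,\phi(u/h_1)\phi(v/h_2).$$
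This lies in the class when $c$ is small. Both $nh_1^{d_1}$ and $mh_2^{d_2}$ tend to infinity.

Suppose $e_2\ge e_1$. Reveal all the values $\phi(v_j/h_2)$. With probability $1-o(1)$, at least one equals one and at most $2mh_2^{d_2}$ are nonzero. Hide one row $T$ as in Lemma 7. Again, loss below $\theta/4$ identifies $T$.

In either observation model, each affected entry contributes at most $\rho\theta^2$ to the divergence. The total is at most
$$2mh_2^{d_2}\rho\theta^2\le2c^2m\rho\,\varepsilon^{2+\gamma_2}\le2c^2\log n.$$
Fano's inequality gives the claim for small $c$. If $e_1>e_2$, hide a column instead and use $\log m\asymp\log n$. ∎

## 6. Computational lower bounds

In the problem $\mathrm{PC}(\kappa,q)$, a vertex set is divided into $\kappa$ known parts of size $q$. Under $H_0$, all edges are independent fair coins. Under $H_1$, one vertex is also chosen independently and uniformly from each part, and the chosen vertices are made a clique.

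**Partite planted clique conjecture** (the $k$-PC conjecture of Brennan and Bresler [5]; see also [7]). *If $\kappa=o(\sqrt{\kappa q})$, no randomized polynomial-time test has a sum of type I and type II errors with limit superior below one.*

The reduction uses Gaussianization [6, 19] and rotation within parts [5]. The additional task is to produce a sample from a smooth graphon with i.i.d. uniform positions.

**Proof of Theorem 1(d).** Suppose such an estimator exists. Put $\gamma=d/\alpha$, and choose $\beta',\zeta$ with
$$
\frac1{2+2\gamma}<\beta'<\min\Big\{\beta,\frac1{2\gamma}\Big\},\qquad
0<\zeta<\min\Big\{\frac12,\ \beta'(1+\gamma)-\frac12\Big\}.
$$
Choose powers of two $q\asymp n^{1/2+\zeta}$ and $r\asymp qn^{-\beta'\gamma}$. Then $r\to\infty$ and $r=o(q)$, so $r$ divides $q$. With $\Phi$ the standard normal distribution function, set
$$
\kappa=\Big\lceil\frac{n\log n}{q}\Big\rceil,\qquad N=\kappa q,\qquad h^d=\frac r{2q},
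$$
$$
\theta=c_1h^\alpha,\qquad \mu=\frac1{\log n},\qquad \theta_0=2\Phi(\mu/r)-1 .
$$
We have $\theta\asymp n^{-\beta'}$ and $\theta_0\asymp n^{\beta'\gamma-1/2-\zeta}/\log n$. Hence $\theta\le\theta_0$ for large $n$. Also $\kappa=o(q)$, so the conjecture applies to $\mathrm{PC}(2\kappa,q)$.

Take an instance of that problem. Keep the $N\times N$ adjacency matrix between the first $\kappa$ parts and the last $\kappa$ parts. Let $z,\bar z\in\{0,1\}^N$ indicate the clique on the two sides, with $z=\bar z=0$ under $H_0$. Condition on these vectors.

*1. Gaussianize.* Let $p_\mu$ be the density of $\mathcal N(\mu,1)$. Independently replace each 1 by a draw from $p_\mu$, and each 0 by a draw from the density proportional to $(2p_0-p_\mu)_+$. The latter can be sampled by rejection from $p_0$, with acceptance probability at least $1/2$. We allow $n$ attempts per entry.

The function $2p_0-p_\mu$ integrates to one, and its average with $p_\mu$ is $p_0$. Its negative part has mass at most
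$$\Pr\big(\mathcal N(\mu,1)>\mu^{-1}\log2\big)=n^{-\omega(1)}.$$
So, up to total variation $o(1)$, the resulting matrix is
$$V=\mu z\bar z^\top+G,$$
where $G$ has i.i.d. standard normal entries.

*2. Spread the signal.* Let $Q$ be an $N\times N$ block diagonal matrix of $r\times r$ Sylvester–Hadamard matrices, with each block inside one part. Since $Q/\sqrt r$ is orthogonal,
$$
QVQ^\top/r=(\mu/r)\,\xi\bar\xi^\top+G',\qquad \xi=Qz,\quad\bar\xi=Q\bar z,
$$
where $G'$ again has i.i.d. standard normal entries.

Each block contains at most one clique vertex. Under $H_1$, therefore, each of $\xi,\bar\xi$ has exactly $\kappa r$ nonzero entries, all equal to $\pm1$.

Take the sign of each entry of $QVQ^\top/r$. Extend these signs to a symmetric array $X$ on all $2N$ vertices, using independent fair signs within each side. Extend $\xi,\bar\xi$ by zero to the opposite sides. The entries $X_{ab}$, $a<b$, are independent signs with
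$$\mathbb EX_{ab}=\theta_0(\xi_a\bar\xi_b+\bar\xi_a\xi_b).$$

*3. Make the signal smooth.* Sample vertices $a_1,\dots,a_n$ uniformly without replacement. Draw $t_1,\dots,t_n$ i.i.d. uniform on $[0,1]^d$. Join $i$ and $j$ independently with probability
$$
\tfrac12\Big(1+\frac\theta{\theta_0}\,\phi(t_i)\phi(t_j)X_{a_ia_j}\Big).
$$
Put $x_i=\xi_{a_i}\phi(t_i)$ and $\bar x_i=\bar\xi_{a_i}\phi(t_i)$. Given all $a_i$ and $t_i$, the edges are independent, with probabilities
$$\tfrac12+\tfrac\theta2(x_i\bar x_j+\bar x_ix_j).$$
Under $H_0$ this is the graph model with $f\equiv1/2$.

Under $H_1$, colour each vertex $a$ according to whether $\xi_a\neq0$, $\bar\xi_a\ne0$, or neither. The colours have proportions $h^d$, $h^d$ and $1-2h^d$. Diaconis and Freedman [9, Theorem 4] show that, for an urn with $P$ balls of $b$ colours, the colour sequences of $n$ draws with and without replacement are within total variation $2bn/P$. Here this bound is $O(1/\log n)$.

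Because $\phi(t_i)$ is symmetric, the signs of $\xi,\bar\xi$ do not affect the law of $(x_i,\bar x_i)_{i\le n}$ given the colours. This sequence is therefore within total variation $o(1)$ of $(g(u_i),\bar g(u_i))_{i\le n}$, with i.i.d. uniform $u_i$. So the output graph is within $o(1)$ of the graph model with graphon $f_2$, which lies in $\mathcal F$ by (7).

All three steps take polynomial time. Using polynomially many bits for real numbers changes the output law by $o(1)$.

*4. Test.* Run the estimator on the output. Reject $H_0$ if $\max_{i\ne j}|\hat M_{ij}-\frac12|>\theta/4$.

Under $f_2$, since $nh^d\to\infty$, with probability $1-o(1)$ there are $i\ne j$ with $g(u_i)=\bar g(u_j)=1$. Then $M_{ij}=\frac12+\frac\theta2$. Since $n^{-\beta}=o(\theta)$, each error probability is at most $1/3+o(1)$. This contradicts the conjecture. ∎

The final result is unconditional and covers all sparsity levels. It uses the low-degree method described in [16]. Such bounds are evidence of hardness but do not by themselves imply it [20].

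**Proposition 8.** Take $f_1$ with $h=\frac14(n\rho)^{-1/(2\alpha+2d)}$ and $\theta=c_1h^\alpha$. Let $\mathbb E_1$ and $\mathbb E_0$ denote expectation under $f_1$ and $f\equiv1/2$. Every polynomial $P$ in the edge indicators, of degree at most $D=\lfloor nh^{2d}\rfloor$, satisfies
$$(\mathbb E_1P)^2\le2\,\mathbb E_0P^2 .$$

Here $D\ge c\,n^{\alpha/(\alpha+d)}$. By contrast, an estimator with loss below $\theta/4\asymp(n\rho)^{-\alpha/(2\alpha+2d)}$ distinguishes the two models.

*Proof.* Under $\mathbb E_0$, products of standardized edge indicators form an orthonormal basis. Under $f_1$, given $x_i=g(u_i)$, the standardized indicator of edge $ij$ has mean $\lambda x_ix_j$. By (8), $\lambda^2\le\rho\theta^2$.

Let $\tilde x$ be an independent copy of $x$, and put $w_i=x_i\tilde x_i$. Summing over edge sets $H$, we get
$$
\sup_P\frac{(\mathbb E_1P)^2}{\mathbb E_0P^2}
=\sum_{|H|\le D}\lambda^{2|H|}\,\mathbb E\prod_{ij\in H}w_iw_j
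\le\sum_{t=0}^D\frac{\lambda^{2t}}{2^t\,t!}\,\mathbb E\Big(\sum_iw_i\Big)^{2t}.
$$
The inequality holds because each set of $t$ edges arises from $2^tt!$ index sequences, and all mixed moments of $w$ are nonnegative.

The $w_i$ are independent, symmetric and bounded by one. Each is nonzero with probability at most $h^{2d}$. Let $B$ count the nonzero ones. Conditioning on the $|w_i|$ and comparing with Gaussian moments gives
$$\mathbb E\Big(\sum_i w_i\Big)^{2t}\le(2t-1)!!\;\mathbb EB^t .$$
Expand $B^t$ over index sequences. Each successive index either repeats one of at most $t$ earlier indices or is new, so $\mathbb EB^t\le(nh^{2d}+t)^t$.

Since $(2t-1)!!\le2^tt!$ and $\rho\theta^2nh^{2d}\le c_1^2\le1/4$, the supremum is at most
$$\sum_{t\ge0}(2\rho\theta^2nh^{2d})^t\le2.\qquad∎$$
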